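# A hyperbolic group with 3-dimensional boundary of rational dimension 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a torsion-free word hyperbolic group whose cohomological dimension is 4 over the integers and 2 over the rationals. Its Gromov boundary is a 3-dimensional compactum of rational cohomological dimension 1.

**Mathematics Subject Classification (2010).** 20F67; 20J06, 55M10, 20F55.

## Introduction.

The problem list [K] records a question of Dranishnikov: can the boundary of a Coxeter group have dimension $n$, for arbitrary $n$, and rational dimension 1? Bestvina asked the same about Markov compacta, the self-similar spaces modelled on Gromov boundaries, and for these Dranishnikov gave a positive answer [Dr2]. Among boundaries of groups, the examples in the literature stop at $n=2$, with the Pontryagin surfaces. In this paper we settle the next case for hyperbolic groups. We state the result first for boundaries (Theorem 1), and then in a more precise form for groups (Theorem 2).

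Recall that $\dim_{\mathbb Q}Z$, for a compactum $Z$, is the largest $j$ such that $\check H^j(Z,A;\mathbb Q)\ne0$ for some closed $A\subset Z$.

**Theorem 1.** *There is a 1-ended torsion-free word hyperbolic group whose Gromov boundary has topological dimension 3 and rational cohomological dimension 1.*

**Theorem 2.** *There is a compact connected locally CAT(−1) complex whose fundamental group $G$ satisfies*
$$\operatorname{cd}_{\mathbb Z}G=\operatorname{cd}_{\mathbb F_2}G=4,\qquad \operatorname{cd}_{\mathbb Z[1/2]}G=\operatorname{cd}_{\mathbb Q}G=2.$$

**Remarks.**

(1) Bestvina and Mess [BeM] found hyperbolic groups with $\operatorname{cd}_{\mathbb Z}=3$ and $\operatorname{cd}_{\mathbb Q}=2$. Further such examples, among Coxeter groups, are given in [Dr1] and [DL]. All published examples known to us satisfy $\operatorname{cd}_{\mathbb Z}\le\frac32\operatorname{cd}_{\mathbb Q}$. We know of no earlier torsion-free group, hyperbolic or not, with $\operatorname{cd}_{\mathbb Q}=2$ and $\operatorname{cd}_{\mathbb Z}>3$.

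(2) The dimension of the boundary of a Coxeter group is read from its nerve by a formula of Davis ([Da], Corollary 8.5.5). Świątkowski [Sw] used this in his criterion for the boundary to be the Sierpiński carpet. The formula suggests proving Theorem 2 with a finite 3-dimensional nerve $L$ whose vertex links are non-orientable surfaces. This cannot work. If such an $L$ has $k$ vertices, then $\chi(L)\ge k/2$, so $H_2(L;\mathbb Q)\neq0$ and the rational dimension is 3. We use instead an infinite nerve with a free action of a 2-dimensional group $\pi$, arranged so that the second homology of the quotient injects into that of $\pi$.

(3) The last step of the construction combines Davis' reflection group trick [Da] with the finite groups of Januszkiewicz and Świątkowski [JS1], in the manner of their developments of billiards [JS2]. The new ingredients are Lemma 2.2 and the construction of the nerve in Section 3.

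(4) We do not decide whether boundaries of rational dimension 1 can have dimension 4 or more. Our groups are not constructed as Coxeter groups, and the argument is specific to the prime 2.

Section 1 reduces Theorem 2 to finding a suitable nerve. Section 2 constructs a non-orientable 3-manifold whose second homology is detected by a map to an aspherical 2-complex. In Section 3 we glue copies of this manifold and tile the result, which gives the nerve. The appendix realizes nerves by convex hyperbolic polyhedra.

## 1. Reflection groups with an unbounded chamber.

Throughout, $R=\mathbb Z[1/2]$, and homology is taken with local coefficients. For a map $Y\to K$ we write $H_*(K,Y;V)$ for the homology of the mapping cylinder relative to $Y$. If a group $\pi$ acts freely on a complex $L$, we put $H_*(\pi,L;V)=H_*(B\pi,L/\pi;V)$.

We use the nerve theorem in the following form. A locally finite cover by subpolyhedra, all of whose non-empty intersections are contractible, has nerve homotopy equivalent to the union. The equivalence is equivariant if a group acts freely on both.

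**1.1 Proposition.** *Let $\pi$ be a torsion-free convex cocompact group of isometries of a real hyperbolic space, with $\operatorname{cd}\pi\le2$. Suppose that $\pi$ acts freely and cocompactly on a 3-dimensional simplicial complex $L$, and that*

(a) *$H_2(\operatorname{Lk}v;A)=0$ for every vertex $v$ and every $R$-module $A$;*

(b) *$H_j(\pi,L;V)=0$ for every $j\ge3$ and every $R\pi$-module $V$;*

(c) *$H_3(L/\pi;\mathbb F_2)\neq0$.*

*Then there is a complex as in Theorem 2.*

A simplicial complex is *$k$-large* if it is flag and has no full cycle of length less than $k$. Suppose we are given a finite set $I$ and groups $Q_J$, for $J\subset I$, increasing with $J$. Let $\Delta_J$ be a simplex with facets indexed by $J$. Put $D_J=(Q_J\times\Delta_J)/\!\sim$, where $(g,x)\sim(g',x)$ if $g^{-1}g'\in Q_{J(x)}$, and $J(x)$ is the set of facets containing $x$.

**1.2 Theorem** ([JS1], Proposition 19.1 and Theorem 14.1).

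(1) *For every finite set $I$ and every $k\ge6$ there are finite groups $Q_J$ as above, with $Q_\emptyset$ trivial and each $Q_{\{i\}}$ of order 2, such that each $D_J$ is a $k$-large simplicial complex.*

(2) *For every finite set of spherical simplices there is $k$ such that every $k$-large piecewise spherical complex built from these simplices is CAT(1).*

The groups in (1) are local groups of a $k$-systolic simplex of finite groups of dimension $|I|$, and the $D_J$ are its local developments.

**Proof of Proposition 1.1:** The assumptions pass to subgroups of finite index. For (b) this is Shapiro's lemma, and for (c) we lift a non-zero 3-cycle. By Proposition A.1 we may therefore assume that $\pi$ acts cocompactly on a simple convex polyhedron $P\subset\mathbb H^N$, with an equivariant family of compact facets $F_v$ whose nerve is $L$, and that adjacent vertices of $L$ lie in different orbits. We call the $F_v$ *mirrors*.

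Let $I$ be the set of vertex orbits. For $x\in P/\pi$ let $J(x)\subset I$ be the set of orbits of mirrors through $x$. The normal links of the faces of $P$ are spherical simplices of finitely many shapes. Choose $k\ge6$ for these shapes by Theorem 1.2(2), and then groups $Q_J$ by Theorem 1.2(1). Let $X$ be a component of
$$(Q_I\times P/\pi)/\!\sim,\qquad (g,x)\sim(g',x)\iff g^{-1}g'\in Q_{J(x)}.$$

The link in $X$ of a point $(g,x)$ is the spherical join of a round sphere with a piecewise spherical complex built from the normal link of $x$ in $P$. Combinatorially, this complex is the join of $D_{J(x)}$ with a simplex, whose vertices correspond to the non-mirror facets through $x$. It is therefore $k$-large, and hence CAT(1). So $X$ is compact and locally CAT(−1) ([BH], II.3 and II.5). In particular $X$ is aspherical, and $G=\pi_1X$ is torsion-free and hyperbolic.

Let $V$ be a $G$-module, and let $X^i$ be the set of points of $X$ lying in at least $i$ mirrors. Write $\partial P$ for the union of the mirrors. By the nerve theorem, $H_*(X,X^1;V)$ is a direct sum of groups
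$$H_*(P/\pi,\partial P/\pi;V)=H_*(\pi,L;V).$$
For a non-empty simplex $\sigma$ put $F_\sigma=\bigcap_{v\in\sigma}F_v$ and $\partial F_\sigma=F_\sigma\cap\bigcup_{v\notin\sigma}F_v$. Since $F_\sigma$ is convex, for $i\ge1$ the group $H_j(X^i,X^{i+1};V)$ is a direct sum of groups
$$H_j(F_\sigma,\partial F_\sigma;V)=\widetilde H_{j-1}(\operatorname{Lk}\sigma;V),\qquad |\sigma|=i,$$
with constant coefficients.

All these groups vanish for $j\ge5$, because $\dim L=3$ and $\operatorname{cd}\pi\le2$. If $V$ is an $RG$-module they vanish for $j\ge3$, by (a) and (b). For a group with a finite classifying space, homological and cohomological dimension agree ([Bi], Theorem 4.6). Hence $\operatorname{cd}_{\mathbb Z}G\le4$ and $\operatorname{cd}_RG\le2$.

By (c), $H_4(\pi,L;\mathbb F_2)\cong H_3(L/\pi;\mathbb F_2)\ne0$. Represent a non-zero class by a relative cellular cycle of $(P/\pi,\partial P/\pi)$, and add up its copies in all chambers of $X$. Each cell in a mirror lies in an even number $|Q_J|$ of chambers, so the sum is a cycle mod 2. Its class is non-zero in $H_4(X,X^1;\mathbb F_2)$, so $\operatorname{cd}_{\mathbb F_2}G\geq4$.

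Finally, $G$ is torsion-free and not free, so $\operatorname{cd}_{\mathbb Q}G\ge2$ by [Du]. This completes the proof.

## 2. A 3-manifold over an aspherical 2-complex.

**2.1 Lemma.** *There is a finite aspherical 2-complex $K$, with one vertex, $m$ edges and at least $m+1$ two-cells, such that $H=\pi_1K$ is isomorphic to a convex cocompact group of isometries of $\mathbb H^7$.*

**Proof:** Let $W$ be the Coxeter group with 8 generators and all exponents $m_{st}$ equal to 4. Its cosine matrix has signature $(7,1)$, so $W$ is generated by reflections in the facets of a finite-sided polyhedron in $\mathbb H^7$. It has no affine special subgroup, so it is convex cocompact (see [DH]).

The Davis complex of $W$ is 2-dimensional, and $\chi(W)=1-\frac82+\frac{28}8=\frac12$. Divide the Davis complex by a torsion-free subgroup of finite index, and collapse a maximal tree. The index is a multiple of 8, so the resulting complex has Euler characteristic at least 2, as required.

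We write $w$ for the orientation character of a manifold, and $V^w$ for a module twisted by $w$.

**2.2 Lemma.** *There are a compact connected 3-manifold $M$, whose boundary consists of four projective planes, and a $\pi_1$-surjective map $f:M\to K$ sending $\partial M$ to the vertex, with the following properties.*

(1) *The preimages of the centres of $m+1$ of the 2-cells are circles $\mu_0,\dots,\mu_m$, near which $f$ is the projection $D^2\times S^1\to D^2$.*

(2) *Let $V$ be an $RH$-module. Suppose that $\pi_1M$ acts on $V$ by affine maps, with linear part $g\mapsto w(g)f_*(g)$, and that every $\mu_j$ acts trivially. Then this action has a fixed point.*

**Proof:** Let $F=\langle x_1,\dots,x_m\rangle$ be the fundamental group of the 1-skeleton of $K$, and let $r_0,\dots,r_m\in F$ be the attaching words of $m+1$ different 2-cells. Let $M_0$ be the connected sum of two copies of $\mathbb{RP}^2\times[0,1]$ and $m$ copies of $S^1\times S^2$. Then
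$$\pi_1M_0=\langle a\mid a^2\rangle*\langle b\mid b^2\rangle*F,\qquad w(a)=w(b)=-1,\quad w(x_i)=1.$$
Let $\varphi:\pi_1M_0\to F$ kill $a$ and $b$.

In this proof $H_1$ denotes homology with coefficients in $\mathbb ZH^w$. An orientation-preserving loop $g$ which is trivial in $H$ has a class $[g]\in H_1$. This class is additive in $g$, and conjugating $g$ by $h$ multiplies it by $w(h)$ times the image of $h$ in $H$.

*Step 1.* Put $\gamma_0=ab$ and $\gamma_i=x_iax_i^{-1}a$. These loops preserve orientation and lie in $\ker\varphi$. We claim that $2H_1(M_0)$ is contained in the $\mathbb ZH$-span of the $[\gamma_i]$.

The twisted 1-chains are generated by the edges of the Cayley graph of $H$, and by loops $a_g,b_g$ at its vertices $g$, with $\partial a_g=\partial b_g=-2g$. Up to sign, the translates of $[\gamma_0]$ are the cycles $a_g-b_g$. The translates of the other $[\gamma_i]$ are the cycles $2e+a_{g'}-a_g$, where $e$ is an edge from $g$ to $g'$. Subtracting cycles of the second kind from twice a given cycle, we can remove all edges. What is left is a combination of cycles of the first kind. This proves the claim.

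*Step 2.* Represent the $\gamma_i$ by disjoint knots in the interior of $M_0$, and let $E$ be the complement of their tubular neighbourhoods. The map $H_1(E)\to H_1(M_0)$ is onto, and its kernel is generated by the meridians. So $2H_1(E)$ lies in the submodule generated by loops on the $m+1$ boundary tori.

Let $B$ be the orientable twisted interval bundle over the Klein bottle. Its first integral homology is $\mathbb Z\oplus\mathbb Z/2$, and the homology of $\partial B$ maps onto $2\mathbb Z$ in the free quotient. Glue a copy $B_i$ of $B$ to each of the tori, in any way, to obtain a manifold $M_1$. Extend $\varphi$ trivially over the $B_i$. Let $z_i$ be a loop in $B_i$ generating the free part of its homology.

By the Mayer–Vietoris sequence, $H_1(M_1)$ is generated by the images of $H_1(E)$ and of the $H_1(B_i)$. For $\xi\in H_1(E)$ we have $2\xi=2\eta+\theta$ in $H_1(M_1)$, where $\eta$ is in the span of the $[z_i]$ and $2\theta=0$. Thus $4(\xi-\eta)=0$. Consequently,

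$(*)$ modulo 2-power torsion, $H_1(M_1)$ is generated over $\mathbb ZH$ by $[z_0],\dots,[z_m]$.

*Step 3.* For each $j$ choose an orientation-preserving loop $\rho_j$ in $M_1$ with $\varphi(\rho_j)=r_j$. It is trivial in $H$, so it has a class $[\rho_j]$. Multiplying $\rho_j$ by conjugates of the $z_i^{\pm1}$ does not change $\varphi(\rho_j)$, and it adds to $[\rho_j]$ an arbitrary element of the span of the $[z_i]$. By $(*)$ we can arrange that $[\rho_j]=[z_j]$ modulo 2-power torsion.

Represent the $\rho_j$ by disjoint knots, with tubular neighbourhoods $S^1\times D^2$. Realize $\varphi$ by a map to the 1-skeleton of $K$ which sends $\partial M_1$ to the vertex, and which on the $j$-th neighbourhood is the projection to $S^1$ followed by the attaching map of the cell $r_j$. Replace each $S^1\times D^2$ by $D^2\times S^1$, and map the latter to that cell by projection to $D^2$. This gives $M$ and $f$, and property (1) holds.

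To prove (2), note that $\pi_1M/\langle\langle\mu_j\rangle\rangle=\pi_1M_1/\langle\langle\rho_j\rangle\rangle$. So an action as in (2) gives an action of $\pi_1M_1$ in which the $\rho_j$ act trivially. Its cocycle defines a $\mathbb ZH$-homomorphism $H_1(M_1)\to V$, which sends $[g]$ to the translation vector of $g$. This homomorphism kills the $[\rho_j]$, and $V$ has no 2-torsion, so it is zero by $(*)$. Hence every orientation-preserving loop which is trivial in $H$ acts trivially.

Now let $\tau\in\pi_1M_1$ be the non-trivial element of a boundary projective plane. Its linear part is $-1$, so it has a unique fixed point $p$. For every $g$ the element $g\tau g^{-1}\tau^{-1}$ acts trivially, so $gp$ is also fixed by $\tau$. Thus $gp=p$, and the lemma follows.

## 3. The nerve, and completion of the proofs of Theorems 1 and 2.

We call the numbers $1,2,3,4$ *colours*, and use them to index the components of $\partial M$.

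**3.1 Lemma.** *There is a finite 2-dimensional simplicial complex $Z$, with subcomplexes $T_1,\dots,T_4$, such that $M$ is the mapping cylinder of $\bigsqcup T_c\to Z$. Moreover, each vertex $u$ of $Z$ can be given two main colours and a third, spare, colour so that:*

(1) *$u\in T_c$ for each of these three colours $c$;*

(2) *a simplex lies in $T_c$ if all its vertices have $c$ as a main colour, except possibly one which has $c$ as its spare colour.*

**Proof:** Let $\widehat M$ be $M$ with its boundary components coned off. We first decompose $\widehat M$ into tetrahedra, each having the four cone points as its vertices.

Take the barycentric subdivision of a fine triangulation. It is properly 4-coloured, and the cone points have colour 1. To change the colour of a cone point $v$ to $c$, subdivide every edge joining $v$ to a vertex of colour $c$, give the new vertices colour 1, and recolour $v$. So we may assume that the $c$-th cone point has colour $c$.

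If several vertices have colour $c$, then by connectedness two tetrahedra with different vertices of colour $c$ share the opposite face. At least one of these two vertices has spherical link. Remove the two tetrahedra and glue the exposed faces in pairs, according to colours. This merges the two vertices and does not change $\widehat M$; it is the cancellation of a 1-dipole [CM]. Repeating this gives the required decomposition.

Let $Z$ be the dual spine. It has a *corner* for each tetrahedron, a *line* of type $\{i,j,k\}$ for each triangle with these colours, and a *face* of type $\{i,j\}$ for each edge with these colours. A face of type $\{i,j\}$ is an embedded polygon, whose sides are alternately of types $\{i,j,k\}$ and $\{i,j,l\}$. Let $T_c$ be the union of the faces whose type contains $c$. Then $M$ is the stated mapping cylinder.

Each line lies in three faces. Put three new vertices on it, one *marked* by each of these faces. The main colours of such a vertex are those of its marking face, and its spare colour is the remaining colour of the line. Give each corner any two main colours and any spare colour. Then (1) holds.

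Triangulate each face $\Phi$ as follows. Join the consecutive vertices marked by $\Phi$, and triangulate the polygon they span by diagonals. (If $\Phi$ is a bigon, this polygon is a single edge.) Each remaining region of $\Phi$ contains one corner. Triangulate it by diagonals joining a non-corner vertex on one side of that corner to a non-corner vertex on the other side.

Thus every diagonal of $\Phi$ either joins lines of different types or joins two vertices marked by $\Phi$. In both cases its endpoints determine $\Phi$, so $Z$ is a simplicial complex.

Suppose that a simplex has all its vertices in $T_c$ but does not lie in $T_c$. Then it contains a diagonal of a face $\Phi$ whose type does not contain $c$. Both ends of this diagonal lie on lines whose type contains $c$, and so on lines of the same type. Hence both are marked by $\Phi$, and both have $c$ as the spare colour. This proves (2).

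**3.2 Lemma.** *There is a finite connected 4-valent graph $\Gamma$ whose edges are properly coloured by $1,\dots,4$, and for each vertex $u$ of $Z$ a connected subgraph $\Gamma_u$ containing all vertices of $\Gamma$, such that:*

(1) *$\Gamma_u$ contains exactly one cycle $O_u$; these cycles have length 9 and are pairwise disjoint;*

(2) *for $u'\ne u$, the graph $\Gamma_{u'}$ does not contain three consecutive edges of $O_u$;*

(3) *each edge of $\Gamma_u$ has a main colour of $u$, or else lies in $O_u$ and has the spare colour of $u$.*

**Proof:** Call a properly 4-coloured 4-valent graph *perfect* if the edges of any two colours form a Hamiltonian cycle. Four of the five factors of a 1-factorization of the complete graph on six vertices form a perfect colouring of the octahedron. Given two perfect graphs, delete a vertex from each and join the loose edges of equal colours. The result is again perfect.

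Join a chain of octahedra in this way, one for each $u$. In each octahedron keep one triangle $t_u$, and delete vertices only from the opposite triangle. By permuting colours beforehand, we may assume that $t_u$ has the three colours of $u$. In the resulting graph, take the Hamiltonian cycle in the main colours of $u$, remove from it an edge not in $t_u$, and add the third edge of $t_u$. We obtain a connected spanning subgraph whose only cycle is $t_u$. It misses one edge of every other triangle $t_{u'}$.

The triangles are disjoint, so there is a 3-fold cover $\Gamma$ in which each $t_u$ unwraps to a cycle $O_u$ of length 9. Let $\Gamma_u$ be the preimage of the subgraph just constructed.

Conditions (1) and (3), together with Lemma 3.1(2), give the following.

$(**)$ *If an edge of colour $c$ lies in $\Gamma_u$ for all vertices $u$ of a simplex of $Z$, then this simplex lies in $T_c$.*

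We now define
$$N=(Z\times\Gamma^{(0)})\ \cup\ \bigcup_e\,T_{c(e)}\times e\ \subset\ Z\times\Gamma,$$
where $e$ runs over the edges of $\Gamma$ and $c(e)$ is the colour of $e$. This is a closed 3-manifold. It consists of copies of $M$, one for each vertex of $\Gamma$, glued by the identity along their boundary components.

Let $K_\Gamma$ be $\Gamma$ with a copy of $K$ attached at each vertex. Map $N$ to $K_\Gamma$ by applying $f$ to each copy of $M$, and projecting a collar of each gluing surface onto the corresponding edge.

**3.3 Lemma.** *For every $R[\pi_1K_\Gamma]$-module $V$ and every $j\ge3$ we have $H_j(K_\Gamma,N;V)=0$.*

**Proof:** Since $K_\Gamma$ is 2-dimensional, we must show that $H_3(N;V)=0$ and that $H_2(N;V)\to H_2(K_\Gamma;V)$ is injective. By Poincaré duality, $H_j(N;V)\cong H^{3-j}(N;V^w)$. The non-trivial loop in a gluing surface acts on $V^w$ as $-1$, so $H^0(N;V^w)=0$.

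Suppose that $\alpha\in H_2(N;V)$ maps to zero. A cocycle dual to $\alpha$ defines an affine action of $\pi_1N$ on $V^w$. The translation vector of a circle $\mu_j$ is the intersection number of $\alpha$ with $\mu_j$. By Lemma 2.2(1), this is up to sign the coefficient of the corresponding 2-cell in the image of $\alpha$, so it is zero.

By Lemma 2.2(2), the stabilizer of each lift of a copy of $M$ in the universal cover of $N$ has a fixed point. The stabilizers of adjacent lifts share an element with linear part $-1$, which has only one fixed point. So all these fixed points coincide, and this point is fixed by $\pi_1N$. The cocycle is therefore a coboundary, and $\alpha=0$.

Consider the loops $\lambda_u=\{u\}\times O_u$ in $N$. Each of them reverses orientation. Indeed, fix an orientation of $M$ near the part of the mapping cylinder lying over $u$, and use it in every copy. It is reversed at each of the nine gluings along $\lambda_u$.

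Let $N^+$ be $N$ with a disc attached along each $\lambda_u$, and let $K^+$ be $K_\Gamma$ with discs attached along the images of these loops. The image of $\lambda_u$ runs once over each edge of $O_u$, and over no other edge of $\Gamma$. So each new disc of $K^+$ has a free edge, and $K^+$ is homotopy equivalent to a wedge of circles and copies of $K$. Put $\pi=\pi_1K^+$. Let $\widetilde N\subset\widetilde N^+$ be the covers of $N\subset N^+$ induced by the universal cover of $K^+$.

**3.4 Lemma.** *The space $\widetilde N^+$ has a locally finite $\pi$-invariant cover by compact subpolyhedra $X_s$, with finitely many orbits, such that:*

(1) *no point lies in more than four of the $X_s$;*

(2) *every non-empty intersection of some of the $X_s$ is contractible;*

(3) *$H_2(\partial X_s;A)=0$ for every $R$-module $A$, where $\partial X_s=X_s\cap\bigcup_{s'\ne s}X_{s'}$.*

**Proof:** *The graph of pieces.* The space $\widetilde N$ projects onto a graph $\mathcal G$. Over a vertex $x$ lies a copy $Z_x$ of the $H$-cover of $Z$. Over an edge $e$ lies a product $T_e\times e$, where $T_e$ is a homeomorphic lift of some $T_c$.

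The lifts of the loops $\lambda_u$ project to cycles of length 9 in $\mathcal G$, which we call *polygons*. Each edge lies in at most one polygon. Filling in the polygons gives the universal cover of $K^+$ with the lifts of the copies of $K$ collapsed to points, and this is simply connected. So every cycle in $\mathcal G$ is a sum mod 2 of edge-disjoint polygons. It follows that the polygons are the only embedded cycles. In particular, a non-backtracking path with at most four consecutive edges in each polygon is a geodesic.

*The tiles.* A *strand* is a lift to $\widetilde N$ of a graph $\{u\}\times\Gamma_u$. It is isomorphic to $\Gamma_u$, because $\lambda_u$ is null-homotopic in $K^+$. Every vertex of every $Z_x$ lies on exactly one strand. A strand projects onto one polygon, which is the projection of no other strand's loop. By Lemma 3.2(2), it runs along at most two consecutive edges of any other polygon. Hence it embeds isometrically in $\mathcal G$.

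On each edge of $\Gamma$ choose distinct interior *cut points*, one for each $u$ such that the edge is not in $\Gamma_u$. Lift them to $\mathcal G$. For a simplex $\tau$ of a complex $T$, let $D(\tau,T)$ be its dual cone in the barycentric subdivision. Recall that the dual cones of a set of vertices meet if and only if these vertices span a simplex $\tau$, and then they meet in $D(\tau,T)$.

For a strand $s$ lying over $u$, let the *tile* $X_s$ be the union of:

- the cones $D(v,Z_x)$, where $v\in Z_x$ is a vertex of $s$;
- the products $D(v,T_e)\times I_e$, where $v$ is as above and $e$ is an edge at $x$ with $v\in T_e$; here $I_e=e$ if $s$ runs over $e$, and otherwise $I_e$ is the segment from $x$ to the cut point of $u$;
- the disc of $\widetilde N^+$ bounded by the loop of $s$.

The tiles cover $\widetilde N^+$. A point of $Z_x$ or $T_e$ lies in at most three dual cones of vertices. Each such cone accounts for one tile, except that over a cut point one of them may account for two. This gives (1).

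*Intersections.* A single tile deformation retracts onto its strand together with its disc, so it is contractible. Its disc meets no other tile.

Let $A_s$ be the projection of $X_s\cap\widetilde N$ to $\mathcal G$. It is connected, contains one polygon, and meets every other polygon in an arc of length less than 4, or not at all. So $A_s$ is convex. For a set $\sigma$ of at least two strands, $A_\sigma=\bigcap_{s\in\sigma}A_s$ is thus convex and contains no polygon. It is a tree, or is empty. Put $X_\sigma=\bigcap_{s\in\sigma}X_s$.

If $A_\sigma$ contains no vertex, then it lies inside one edge. In this case $X_\sigma$ is empty or is the product of a dual cone with $A_\sigma$.

Otherwise, at each vertex $x$ of $A_\sigma$ the strands determine a set $\tau_x$ of vertices of $Z_x$. If an edge $e=[x,y]$ lies in $A_\sigma$, then all strands of $\sigma$ run over $e$. By $(**)$, if $\tau_x$ is a simplex of $Z_x$, then it is a simplex of $T_e$, and hence $\tau_y$ is a simplex of $Z_y$. So either all the $\tau_x$ are simplices or none is.

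If none is, then $X_\sigma$ is empty. If all are, then $X_\sigma$ consists of the cones $D(\tau_x,Z_x)$, joined in the pattern of a tree by the products $D(\tau_x,T_e)\times e$, together with products over proper subsegments of edges. The latter retract into the cones, so $X_\sigma$ is contractible. This proves (2).

*Frontiers.* The set $U=(X_s\cap\widetilde N)\setminus\partial X_s$ is open in the manifold $\widetilde N$. It is connected and contains an orientation-reversing loop, namely the loop of $s$. The tile $X_s$ is contractible, and attaching its disc does not affect $H_3$. Hence
$$H_2(\partial X_s;A)\cong H_3(X_s,\partial X_s;A)\cong H^0(U;A^w)=0,$$
where the second isomorphism is Poincaré duality. This proves (3).

**Proof of Theorem 2:** The group $\pi$ is a free product of finitely many copies of $H$ and a finitely generated free group. So it is torsion-free, and $\operatorname{cd}\pi\le2$. Acting on $\mathbb H^8$, each factor is convex cocompact with non-empty domain of discontinuity. By the Klein combination theorem [Ma], $\pi$ is isomorphic to a convex cocompact group.

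Let $L$ be the nerve of the cover from Lemma 3.4. It has dimension at most 3. The group $\pi$ acts on it cocompactly with finite stabilizers, and hence freely. By the nerve theorem, $L$ is $\pi$-homotopy equivalent to $\widetilde N^+$, and the link of the vertex $s$ is homotopy equivalent to $\partial X_s$. We check the three conditions of Proposition 1.1.

Condition (a) is Lemma 3.4(3). The complex $K^+$ is aspherical, and $K^+$, $N^+$ arise from $K_\Gamma$, $N$ by attaching the same discs. So
$$H_j(\pi,L;V)=H_j(K^+,N^+;V)=H_j(K_\Gamma,N;V),$$
and (b) follows from Lemma 3.3. Finally,
$$H_3(L/\pi;\mathbb F_2)=H_3(N^+;\mathbb F_2)=H_3(N;\mathbb F_2)\neq0,$$
since $N$ is a closed 3-manifold. This is (c), and Proposition 1.1 completes the proof.

**Proof of Theorem 1:** Write the group from Theorem 2 as a free product of 1-ended groups and a free group. One of the 1-ended factors, say $G_1$, has $\operatorname{cd}_{\mathbb Z}G_1=4$. It is hyperbolic, and $\operatorname{cd}_{\mathbb Q}G_1=2$. By the theorem of Bestvina and Mess ([BeM], Corollary 1.4; see also [Be]),
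$$\dim\partial G_1=\operatorname{cd}_{\mathbb Z}G_1-1=3,\qquad \dim_{\mathbb Q}\partial G_1=\operatorname{cd}_{\mathbb Q}G_1-1=1.$$

## Appendix.

Here we prove the realization statement used in Section 1. A *convex polyhedron* is the intersection of a locally finite family of closed half-spaces. It is *simple* if the bounding hyperplanes through any of its points are in general position.

**A.1 Proposition.** *Let $\pi$ be a torsion-free convex cocompact group of isometries of $\mathbb H^n$, acting freely and cocompactly on a simplicial complex $L$. After passing to a subgroup of finite index, adjacent vertices of $L$ lie in different orbits, and $\pi$ acts cocompactly on a simple convex polyhedron $P\subset\mathbb H^N$, for some $N$, with an equivariant family of compact facets $F_v$ whose nerve is $L$.*

**Proof:** Choose equivariantly a point $p_v\in\mathbb H^n$ for each vertex $v$. Let $D$ bound $d(p_u,p_v)$ for adjacent $u,v$. Since $\pi$ is residually finite, we may assume that $d(p_u,p_v)>2D$ for distinct vertices in the same orbit. Let $I$ be the set of vertex orbits, and write $[v]$ for the orbit of $v$.

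Put $N=n+|I|$. Identify $\mathbb H^N$ projectively with the set of pairs $(x,y)$, where $x$ lies on the hyperboloid $\mathbb H^n$ and $y\in\mathbb R^I$ satisfies $|y|<1$. The group $\pi$ acts on the first coordinate. For small $\varepsilon>0$ put
$$\ell_v(x,y)=\varepsilon\cosh d(x,p_v)-y_{[v]}.$$
These functions are restrictions of linear forms.

For each non-empty simplex $\sigma$ choose equivariantly a vertex $u\in\sigma$. Let $q_\sigma=(p_u,y)$, where $y_{[v]}=\varepsilon\cosh d(p_u,p_v)$ for $v\in\sigma$, and the other coordinates of $y$ are zero. For small $\varepsilon$ this is a point of $\mathbb H^N$. The forms $\ell_v$ with $v\in\sigma$ are independent and vanish at $q_\sigma$. All the other $\ell_v$ are positive at $q_\sigma$, by the choice of $D$. We use three families of half-spaces.

(i) The half-spaces $\{\ell_v\ge0\}$.

(ii) Consider the minimal non-faces $U$ of $L$ for which the $\ell_v$, $v\in U$, have a common zero. The set $\{\ell_v\le0\}$ has bounded projection to $\mathbb H^n$, so there are finitely many orbits of such $U$. Choose $u\in U$ equivariantly, and take the half-space on which
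$$\sum_{v\in U}\ell_v(x,y)-\delta\cosh d(x,p_u)\ge0.$$
For $0<\delta\le\varepsilon/2$, its complement has uniformly bounded projection to $\mathbb H^n$. At each $q_\sigma$ the sum is positive, since $U\not\subset\sigma$. So for small $\delta$ this half-space contains every $q_\sigma$ in its interior. It contains no common zero of the $\ell_v$, $v\in U$.

(iii) Let $C$ be the closed convex hull of the points $q_\sigma$; it is cocompact. For a point $z$ at distance 2 from $C$, take the half-space which contains $C$ and is bounded by the perpendicular bisector of the shortest segment from $z$ to $C$. Choose finitely many orbits of these half-spaces whose open complements cover all such points $z$.

For each half-space in (i)–(iii), the closure of its complement in $\mathbb H^N\cup\partial\mathbb H^N$ misses the limit set of $\pi$. So the whole family is locally finite, and each bounding hyperplane meets only finitely many of its translates. The intersection $P$ of the family lies in the 2-neighbourhood of $C$, by (iii). Hence $P$ is cocompact, and the faces $F_v=P\cap\{\ell_v=0\}$ are compact. If $\sigma\in L$, then the $F_v$ with $v\in\sigma$ meet at $q_\sigma$. If a set of vertices is not a simplex, then the corresponding $F_v$ have empty intersection, by (ii).

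Pass to a further subgroup of finite index, so that distinct hyperplanes in one orbit are disjoint. We can then perturb the finitely many orbits independently, to bring the hyperplanes into general position. A small perturbation preserves local finiteness and cocompactness. It preserves the non-empty intersections of the $F_v$, by transversality at the points $q_\sigma$, and the empty ones, by compactness. The perturbed polyhedron is as required.
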